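# Density One Non-vanishing of Central $L$-values on $U(n)$ Via the Theta Kernel

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. The geometric side: The main term of the theta kernel
3. A bound for the sum of the remaining terms
4. The spectral side
5. Proof of the theorems, granting the measure
6. The measure

## 1. Introduction

For any integer $n\ge 1$ and any imaginary quadratic field $E\subset\mathbb C$, let $G$ be the unitary group of a positive definite Hermitian space $V$ of dimension $n$ over $E$. Write $\mathcal O$, $D$ and $\eta$ for the ring of integers, discriminant and quadratic character of $E$. Fix a unitary Hecke character $\mu$ of $E$ with
$$\mu|_{\mathbb A^\times}=\eta^n,\qquad \mu_\infty(z)=(z/|z|)^n. \tag{1.1}$$
An irreducible automorphic representation $\pi$ of $G(\mathbb A)$ has a completed standard $L$-function $L(s,\pi\times\mu)$, of degree $2n$ over $\mathbb Q$ ([LR], [Ya]). Its center is $s=\frac12$, and it has a root number $\varepsilon(\pi)=\pm1$.

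Let $\lambda_1\ge\dots\ge\lambda_n$ be the highest weight of $\pi_\infty$. We say that $\pi$ has *polynomial weight* if $\lambda_n\ge0$, and we then call $\sum\lambda_i$ its *degree*. For a compact open subgroup $K\subset G(\mathbb A_f)$, let $\mathcal F_K(k)$ be the family of $\pi$ of polynomial weight and degree at most $k$ with $\pi^K\neq0$, counted with multiplicity. Let $\mathcal F^+_K(k)$ be the subfamily where $\varepsilon(\pi)=+1$.

We show that, for almost all members of this family, the root number is the only cause of central vanishing.

**Theorem A.** *Let $n$, $E$, $V$, $\mu$ and $K=\prod_qK_q$ be arbitrary, and suppose that $\mathcal F^+_K(k)$ is non-empty for some $k$. Then, as $k\to\infty$, we have $|\mathcal F^+_K(k)|\asymp k^{n(n+1)/2}$ and*
$$\frac{\big|\{\pi\in\mathcal F^+_K(k):\ L(\frac12,\pi\times\mu)\ne0\}\big|}{|\mathcal F^+_K(k)|}\ \longrightarrow\ 1 .$$

The level may also grow, with the weight fixed or not. Let $p$ be an odd prime which splits in $E$ and above which $\mu$ is unramified. Fix $K^p=\prod_{q\ne p}K_q$. Put $H_0=\mathrm{GL}_n(\mathbb Z_p)\subset G(\mathbb Q_p)$, and $H_m=1+p^mM_n(\mathbb Z_p)$ for $m\ge1$. Let
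$$\mathcal A^*\subset\mathcal A^+\subset\mathcal A$$
be the following spaces of automorphic forms. The space $\mathcal A$ is spanned by the $\pi$ of polynomial weight, $\mathcal A^+$ by those with $\varepsilon(\pi)=+1$, and $\mathcal A^*$ by those which in addition have $L(\frac12,\pi\times\mu)\neq0$. The suffix $(m,k)$ denotes the $K^pH_m$-invariant part of degree at most $k$.

**Theorem B.** *There is a constant $\beta$ such that, as $m+k\to\infty$,*
$$\frac{\dim\mathcal A^+(m,k)}{\dim\mathcal A(m,k)}\to\beta\qquad\text{and}\qquad\frac{\dim\mathcal A^*(m,k)}{\dim\mathcal A(m,k)}\to\beta .$$
*One has $\beta>0$ unless all the spaces $\mathcal A^+(m,k)$ are zero. For $m\ge1$ the second ratio is at least $\beta-O\big(p^{-m}(k+1)^{-1}\big)$.*

Both theorems are unconditional. The proofs use neither the endoscopic classification nor the Ramanujan conjecture.

Non-vanishing with density one is what Katz and Sarnak ([KS]) predict for such families. For modular forms of large level, Duke ([Du]) obtained many non-zero central values. Iwaniec and Sarnak ([IS]) reached one half of the even forms, and tied quantitative progress beyond one half to the Landau–Siegel zero. Ramakrishnan and Rogawski ([RR]) approached the problem through the relative trace formula, and obtained simultaneous non-vanishing with a prescribed Hecke eigenvalue. Michel, Ramakrishnan and Yang ([MRY]) carried that method to $U(2,1)\times U(1,1)$, where the number of non-zero values found is a small power of the size of the family. For first moments in arbitrary rank, see [NV].

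Stronger results are known in low rank. For $n=1$, Greenberg ([Gr]) and Rohrlich ([Ro]) showed that there are only finitely many exceptions. For $n=2$ there are non-vanishing theorems for the anticyclotomic twists of a fixed form, such as those of Hsieh ([Hs]). Recently Jin ([Ji]) proved non-vanishing for every even eigenform on $\mathrm{SL}_2(\mathbb Z)$, and Xue ([Xu]) proved density one for each fixed quadratic twist. Both use the special structure of modular forms modulo $2$. We know of no earlier density one theorem for the families above when $n\ge3$.

As an application we get an analogue, in every rank, of Corollary B of [RR], with any number of factors and with a positive proportion.

**Corollary C.** *Keep the hypotheses of Theorem A. Let $\mu_1,\dots,\mu_t$ satisfy (1.1) and agree with $\mu$ at every non-split prime. Let $\ell$ be a split prime with $K_\ell$ maximal, and let $J\subset(\mathbb C^\times)^n/S_n$ be an open set meeting the image of $(S^1)^n$. Then for large $k$ there are $\gg k^{n(n+1)/2}$ members $\pi$ of $\mathcal F_K(k)$ such that*

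*(i) the Satake parameter of $\pi_\ell$ lies in $J$; and*

*(ii) $L(\frac12,\pi\times\mu_1)\cdots L(\frac12,\pi\times\mu_t)\ne0$.*

By the Rallis inner product formula, it suffices to prove that the theta series coming from definite unitary groups in $n$ variables span almost all of $\mathcal A^+$. We do this in three steps.

1. We compute the trace and the Hilbert–Schmidt norm of the theta kernel of level $p^m$, averaged over anticyclotomic twists. This shows that almost every $\pi$ has *some* twist which is a theta lift.
2. We show that the theta series of all weights and all levels $p^m$ are given by one matrix over the non-commutative Iwasawa algebra of $H_1$. Their density is bounded below by the normalized rank of this matrix.
3. The Weierstrass preparation theorem removes the twist, and so the first step bounds that rank from below.

The idea of combining an archimedean average with $p$-adic interpolation is Greenberg's, in the case $n=1$. The interpolation of theta lifts and of doubling integrals is studied in [HLS], [EHLS] and [Ma]; see also [Fi] for $n=1$. Loeffler ([Lo]) pointed out that in a range of weights like ours such interpolation should need no ordinarity. The passage from Iwasawa rank to growth of dimensions goes back to Harris ([Ha]); see also [BLLS].

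The restriction on the weight is essential to the method. The archimedean exponents of $L(s,\pi\times\mu)$ are the numbers $\lambda_i+n-i+\frac12$, and polynomial weight means that they are all positive. We prove nothing when they have mixed signs. We also obtain no lower bound for the non-zero values.

## 2. The geometric side: The main term of the theta kernel

### 2.1. The Weil representation

Fix $p$ and $K^p$ as in Theorem B, and write $p\mathcal O=\mathfrak p\bar{\mathfrak p}$. The letter $q$ denotes a prime other than $p$. We put $G_q=G(\mathbb Q_q)$ and give $K_q$ volume $1$. Implied constants never depend on $m$ or $k$.

Let $W$ be a second positive definite Hermitian space of dimension $n$, with unitary group $G'$, and put $U=V\otimes_EW$. Since $p$ splits, $V$ and $W$ have orthogonal bases whose vectors have $p$-unit norm. We use these to identify $G(\mathbb Q_p)=\mathrm{GL}(V_{\mathfrak p})$ with $\mathrm{GL}_n(\mathbb Q_p)$. Theorem B does not depend on this identification. Put
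$$M=M_n(\mathbb Z_p),\qquad H=H_1,\qquad X=G(\mathbb Q)\backslash G(\mathbb A_f)/K^p,\qquad X_m=X/H_m .$$
The groups $G(\mathbb Q)\cap xK^pHx^{-1}$ are finite and torsion-free, hence trivial. By weak approximation, $X$ is therefore a disjoint union of free orbits $x_1H,\dots,x_hH$ with $x_i\in G(\mathbb A_f^p)$.

Give $U$ the symplectic form $\mathrm{tr}_{E/\mathbb Q}\big((u,v)/\sqrt D\big)$, and let $\psi$ be the standard character of $\mathbb A/\mathbb Q$. Let $\rho(u)$, for $u\in U(\mathbb A)$, be the Heisenberg operators. Let $\omega$ be the Weil representation of $G(\mathbb A)\times G'(\mathbb A)$ on the same space, split by means of $\mu^{-1}$ ([Ku], [HKS]). Thus $\omega(g)\rho(u)\omega(g)^{-1}=\rho(gu)$. We write $\omega=\omega_\infty\otimes\omega^p\otimes\omega_p$ and use the following models.

*At infinity* we use the Fock model $\omega_\infty=\mathrm{Sym}(U_{\mathbb C})$, where $U_{\mathbb C}=U\otimes_E\mathbb C$. For a suitable sign of $\sqrt D$ and a constant $\kappa>0$, the Heisenberg operators act on its completion by
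$$\rho(z)=\exp(z-\kappa\,\partial_z),\qquad\text{so that}\qquad\rho(z)1=e^{-\kappa(z,z)/2}\exp(z). \tag{2.1}$$
Here $\partial_z$ is the derivation extending $u\mapsto(u,z)$. The choice of $\mu_\infty$ cancels the metaplectic factor $\det^{n/2}$, so $G(\mathbb R)$ acts on $\mathrm{Sym}(U_{\mathbb C})$ in the natural way.

*At $p$* the symplectic form identifies $U_{\bar{\mathfrak p}}$ with the dual $U_{\mathfrak p}^*$. Our bases identify both $U_{\mathfrak p}$ and $U_{\mathfrak p}^*$ with $M_n(\mathbb Q_p)$. We take $\omega_p$ to be the space of Schwartz functions of $\xi\in U^*_{\mathfrak p}$. An element $u_1\in U_{\mathfrak p}$ acts by multiplication by $\psi_p(-\xi(u_1))$, an element $u_2\in U_{\bar{\mathfrak p}}$ acts by $\varphi(\xi)\mapsto\varphi(\xi+u_2)$, and
$$\rho(u_1+u_2)=\psi_p\big(-\tfrac12u_2(u_1)\big)\rho(u_1)\rho(u_2).$$
For $g\in G(\mathbb Q_p)$ we have
$$\omega(g)\varphi(\xi)=\mu'(\det g)\,|\det g|^{n/2}\varphi(\xi g), \tag{2.2}$$
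where $\mu'$ is a local component of $\mu^{\pm1}$. The group $G'(\mathbb Q_p)$ acts similarly on the left. The same formula holds at every split prime. At $p$ the character $\mu'$ is unramified, so $H$ acts by right translation.

Let $\Theta$ be the theta distribution. It is invariant under $\rho(U)$ and under $G(\mathbb Q)\times G'(\mathbb Q)$. For $\mathbf v\in\omega$ put $\theta_{\mathbf v}(g)=\Theta(\omega(g)\mathbf v)$. This function on $G(\mathbb A)$ belongs to $\mathcal A$. If $\Phi\in\omega^p$ is fixed by $K^p$ and $\varphi\in\omega_p$, then $\theta_{\Phi,\varphi}:=\theta_{1\otimes\Phi\otimes\varphi}$ is a function on $X$.

### 2.2. Doubling and the height

We recall the doubling formalism from [LiJ] and [HKS, §1]. Let $G^\square=U(V\oplus-V)$, with the embedding $\jmath:G\times G\to G^\square$. Let $P$ be the stabilizer of the diagonal $V^\Delta$. The Weil representation $\omega^\square$ of $G^\square(\mathbb A)$ acts on Schwartz functions on $U(\mathbb A)$. The Levi factor $\mathrm{GL}(V)$ of $P$ acts by linear changes of variable, and
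$$|\omega^\square(b)\Psi(0)|=|\det(b|V^\Delta)|_E^{n/2}\,|\Psi(0)|\qquad(b\in P).$$
The map
$$\mathbf v\otimes\bar{\mathbf v}'\ \longmapsto\ \Psi(u)=\langle\rho(u)\mathbf v,\mathbf v'\rangle$$
intertwines $\omega\otimes\bar\omega$ with $\omega^\square\circ\jmath$, up to a unitary character of the second factor. After scaling $\Theta$, Poisson summation gives
$$\Theta(\mathbf v)\overline{\Theta(\mathbf v')}=\sum_{u\in U}\langle\rho(u)\mathbf v,\mathbf v'\rangle. \tag{2.3}$$

Choose a $K^p$-stable $\mathcal O$-lattice $\mathcal L\subset V$ which at $p$ is spanned by our basis. Put
$$B(g)=\prod_qB_q(g_q),\qquad B_q(g_q)=[\mathcal L_q:\mathcal L_q\cap g_q\mathcal L_q]\qquad(g\in G(\mathbb A^p_f)).$$
Let $\mathcal B_v=\mathcal L_v\oplus\mathcal L_v$ for finite $v$, and let $\mathcal B_\infty$ be the product of the unit balls. Define the height on $G^\square(\mathbb A)$ by
$$\mathrm{Ht}=\prod_v\mathrm{Ht}_v,\qquad\mathrm{Ht}_v(g)=\frac{\mathrm{vol}(V_v^\Delta\cap g\mathcal B_v)}{\mathrm{vol}(V_v^\Delta\cap\mathcal B_v)}.$$
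Then $\mathrm{Ht}(bg)=|\det(b|V^\Delta)|_E\,\mathrm{Ht}(g)$ for $b\in P(\mathbb A)$, and $\mathrm{Ht}_q(\jmath(g,1))=B_q(g)^{-1}$.

By the Iwasawa decomposition, $|\omega^\square(g)\Psi(0)|\ll_\Psi\mathrm{Ht}_v(g)^{n/2}$ at each place. Equality holds for the spherical vector at an unramified place, in particular at $p$. Hence every matrix coefficient of $\omega_q$ satisfies
$$|\langle\omega(g)\Phi,\Phi'\rangle|\ll B_q(g)^{-n/2}, \tag{2.4}$$
with equality for the unramified unit vector at almost all $q$.

We also need the Cartan decomposition $G_q=\bigsqcup_zK^\circ_qzK^\circ_q$. Here $K_q^\circ$ is a special maximal compact subgroup, equal to $K_q$ for almost all $q$. For split $q$, the representatives $z$ are indexed by integers $a_1\ge\dots\ge a_n$. For non-split $q$, they are indexed by integers $a_1\ge\dots\ge a_s\ge0$, where $s$ is the Witt index. Let $q_E$ be the norm of a prime above $q$, and put
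$$\|z\|=q_E^{\sum|a_i|},\qquad\delta(z)=q_E^{\sum(n+1-2i)a_i}.$$
On the double coset of $z$ we have, uniformly in $q$ by Macdonald's formula for the volume,
$$B_q\asymp\|z\|,\qquad\mathrm{vol}(K^\circ_qzK^\circ_q)\ll\delta(z)\le\|z\|^{n-1}. \tag{2.5}$$

### 2.3. The test function

Let $q$ be non-split. There are two Hermitian spaces $W^\pm$ of dimension $n$ over $E_q$. Let $\omega^\pm$ be their Weil representations, restricted to $G_q$, and let $\mathcal C^\pm$ be the span of the matrix coefficients of $\omega^\pm$. We quote two results.

**Dichotomy** ([HKS], [GI, Theorem 11.1]). *Each irreducible smooth representation of $G_q$ is a quotient of exactly one of $\omega^+$ and $\omega^-$. For almost all $q$, the representations with a $K_q$-fixed vector belong to the space which has a self-dual lattice.*

**The degenerate principal series** ([KuS]). *The representation of $G^\square_q$ unitarily induced from the character $\mu^{-1}\circ\det$ of $P$ is spanned by the functions $g\mapsto\omega^\square(g)\Psi(0)$ attached to $W^+$ and to $W^-$.*

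The first lemma is our substitute for the Ramanujan conjecture.

**Lemma 1.** *There are an open subgroup $K'\subset K_q$ with idempotent $e'$, finitely many elements $T_i$ of its Hecke algebra, and constants $c_i$ strictly larger than the norm of $T_i$ on $L^2(G_q)$, with the following property. Call an irreducible unitary representation $\sigma$ with $\sigma^{K_q}\ne0$ nearly tempered if $\|\sigma(T_i)\|\le c_i$ for all $i$. Then for $f\in\mathcal C^\pm$,*
$$\int_{G_q}|f(g)|\ \sup_{\sigma\text{ nearly tempered}}\|e'\sigma(g)e'\|\ dg<\infty .$$

*Proof.* Take $K'$ normal in $K^\circ_q$ and with an Iwahori factorization. The representatives $z$ may be chosen to form a free commutative monoid with generators $z_1,\dots,z_s$. Then $z\mapsto e'ze'$ is multiplicative ([Ca, Lemma 4.1.5]), and so is $b(z)=\delta(z)^{-1/2}\|z\|^{1/4}$.

By [CHH] and Harish-Chandra's bound for the spherical function $\Xi$, the norm of $e'ze'$ on $L^2(G_q)$ is $\ll\delta(z)^{-1/2}\|z\|^{1/8}$. For $N$ large, $T_i=e'z_i^Ne'$ therefore has norm less than $c_i=b(z_i^N)$.

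If $\sigma$ is nearly tempered, multiplicativity and the normality of $K'$ give $\|e'\sigma(g)e'\|\ll b(z)$ on the double coset of $z$, uniformly in $\sigma$. By (2.4) and (2.5) the integral is
$$\ll\sum_z\delta(z)\|z\|^{-n/2}b(z)\le\sum_z\|z\|^{-1/4}<\infty.\qquad\square$$

Tempered representations with a $K_q$-fixed vector are nearly tempered, since they are weakly contained in $L^2(G_q)$.

**Proposition 2.1.** *There are bi-$K_q$-invariant functions $f^\pm\in\mathcal C^\pm$ with $f^++f^-=\mathbf 1_{K_q}$. They have the following properties.*

*(a) If $\sigma$ is nearly tempered, then $\sigma(\bar f^\pm)$ is the identity on $\sigma^{K_q}$ when $\sigma$ is a quotient of $\omega^\pm$, and is zero otherwise.*

*(b) The number $\beta_q(W^\pm):=f^\pm(1)$ equals $\|f^\pm\|_2^2$.*

*(c) $\beta_q(W^\pm)>0$ if and only if some irreducible quotient of $\omega^\pm$ has a $K_q$-fixed vector.*

*Proof.* The set $P\,\jmath(G_q\times1)$ is open in $G_q^\square$, and $P\cap\jmath(G_q\times1)$ is trivial. So $\mathbf 1_{K_q}$ is the restriction to $\jmath(G_q\times1)$ of an element of the degenerate principal series. The restriction of $\omega^\square(\cdot)\Psi(0)$ lies in $\mathcal C^\pm$. Thus $\mathbf 1_{K_q}\in\mathcal C^++\mathcal C^-$, and averaging over $K_q\times K_q$ gives $f^\pm$.

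(a) Let $\sigma$ be nearly tempered. It is spanned by translates of $K'$-fixed vectors, so by Lemma 1 the integral
$$\int_{G_q}\overline{\langle\omega^\pm(g)\Phi,\Phi'\rangle}\,\langle\sigma(g)v,v'\rangle\,dg$$
converges for all smooth vectors. For fixed $\Phi$ and $v$ it is an invariant pairing in $(\Phi',v')$. It therefore vanishes unless $\sigma$ is a quotient of $\omega^\pm$. Since $\sigma(\bar f^+)+\sigma(\bar f^-)=1$ on $\sigma^{K_q}$, dichotomy gives (a).

(b) Let $f\in\mathcal C^\pm$ be bi-$K_q$-invariant. Its truncations converge in $L^2$ by (2.4) and (2.5). They converge uniformly on the tempered dual by Lemma 1. So the Plancherel formula applies to $f$. By the vanishing just proved, the bi-$K_q$-invariant parts of $\mathcal C^+$ and $\mathcal C^-$ are orthogonal. Hence $\|f^\pm\|_2^2=\langle f^\pm,\mathbf 1_{K_q}\rangle=f^\pm(1)$.

(c) If $f^\pm\ne0$, then $\sigma(\bar f^\pm)\ne0$ for some tempered $\sigma$, and (a) applies. Conversely, suppose a quotient of $\omega^\pm$ has a $K_q$-fixed vector. Then $\omega^\pm$ has a $K_q$-fixed unit vector. Its diagonal coefficient $f$ satisfies $1=\langle f,\mathbf 1_{K_q}\rangle=\langle f,f^\pm\rangle$, so $f^\pm\ne0$. $\square$

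For the global space $W$ put
$$\beta_W=\prod_{q\text{ non-split}}\beta_q(W_q).$$
We have $\beta_q(W^+)+\beta_q(W^-)=1$. By (c) and dichotomy, almost all factors of $\beta_W$ equal $1$, and $\beta_W\neq0$ for only finitely many isomorphism classes of $W$.

Let $S$ be a finite set of primes $q$, containing all those at which any of the data are ramified. Define $f=\prod_qf_q$ on $G(\mathbb A_f^p)$ as follows.

- For non-split $q\in S$, let $f_q$ be the function $f^\pm$ belonging to $W_q$.
- For split $q\in S$, let $f_q=\mathbf 1_{K_q}$. By (2.2) this is the diagonal coefficient of a multiple of $\mu'(\det)^{-1}\mathbf 1_{K_q}$.
- For $q\notin S$, let $f_q$ be the diagonal coefficient of the unramified unit vector.

Then $f(1)=\beta_W$, and $f$ is a finite sum $\sum_\iota\langle\omega(\cdot)\Phi_\iota,\Phi'_\iota\rangle$ with $K^p$-fixed vectors $\Phi_\iota,\Phi'_\iota\in\omega^p$. For $m\ge1$ we consider the kernel on $X_m\times X_m$ given by
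$$\mathcal K_m(y,x)=\frac1{[H:H_m]}\sum_\iota\sum_\varphi\theta_{\Phi_\iota,\varphi}(y)\,\overline{\theta_{\Phi'_\iota,\varphi}(x)} .$$
Here $\varphi$ runs over the $L^2$-normalized characteristic functions of the cosets $\xi H_m=\xi+p^mM$ contained in $H$.

### 2.4. The dominant terms

**Proposition 2.2.** *Fix $j\ge1$ and $Y\ge1$. As $m\to\infty$,*
$$\mathcal K_m(xg,x)=f(g^p)\,\mathbf 1_{H_m}(g_p)+o(1),$$
*uniformly for $x\in G(\mathbb A_f)$, $B(g^p)\le Y$ and $g_p\in H_{m-j}$.*

*Proof.* We may assume $x\in x_iK^pH$. By (2.3) and (2.1),
$$\mathcal K_m(xg,x)=\sum_{u\in U}e^{-\kappa(u,u)/2}\ \tau(x_p^{-1}u)\ \sum_\iota\langle\rho((x^p)^{-1}u)\,\omega(g^p)\Phi_\iota,\Phi'_\iota\rangle,$$
where
$$\tau(u)=\frac1{[H:H_m]}\sum_\varphi\langle\rho(u)\omega(g_p)\varphi,\varphi\rangle .$$
Since $x^p$ and $g^p$ lie in compact sets, the sum over $\iota$ is bounded and is supported in a fixed compact subset of $U(\mathbb A_f^p)$. Also $|\tau|\le1$ and $\tau(0)=\mathbf 1_{H_m}(g_p)$. So $u=0$ gives the main term.

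Write $u=u_1+u_2$ at $p$. The term of $\tau(u)$ belonging to $\xi$ vanishes unless
$$u_1\in p^{-m}M\qquad\text{and}\qquad u_2\equiv\xi g_p^{-1}-\xi\pmod{p^m}.$$
In that case it equals $\psi_p(-\xi(u_1))$ times a factor independent of $\xi$. The congruence forces $u_2\in p^{m-j}M$, and it depends only on $\xi$ modulo $p^j$. Summing over a class modulo $p^j$ gives zero unless $u_1\in p^{-j}M$.

Hence only $u\in\mathfrak p^{-j}\bar{\mathfrak p}^{\,m-j}\mathcal M$ contribute, for a fixed $\mathcal O$-lattice $\mathcal M\subset U$. The points of this lattice are at mutual distance $\gg p^{m/2-j}$. So the sum of the Gaussian over its non-zero points tends to $0$. $\square$

### 2.5. The remaining terms

For $y\in M_n(\mathbb Q_p)$, let $I(y)$ be the index in $\mathbb Z_p^n$ of $\{v\in\mathbb Z_p^n: vy\in\mathbb Z_p^n\}$. For $g\in\mathrm{GL}_n(\mathbb Q_p)$ put
$$\Delta_m(g)=|\det g|^{n/2}\,I\big(p^{-m}(g-1)\big)^{-n}.$$

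**Proposition 2.3.** *There is a constant $C$, independent of $m$, with the following property. For all $x,y\in G(\mathbb A_f)$ there is $g\in x^{-1}G(\mathbb Q)y$ with*
$$|\mathcal K_m(y,x)|\le C\,B(g^p)^{-n/2}\Delta_m(g_p)\qquad\text{and}\qquad B(g^p)\le Cp^{mn}.$$

*Proof.* The computation in the preceding proof, with $g_p=1$, gives
$$\frac1{[H:H_m]}\sum_\varphi\langle\rho(u)\varphi,\varphi\rangle=\Psi_1(u_1)\,\mathbf 1_{p^mM}(u_2).$$
Here $\Psi_1(u_1)$ is the mean of $\psi_p(-\xi(u_1))$ over $\xi\in H$, which does not depend on $m$.

Let $t_m$ be the central element of the Levi factor at $p$ that sends $\Psi(u_1,u_2)$ to $p^{mn^2/2}\Psi(u_1,p^{-m}u_2)$, up to a constant of modulus $1$. By (2.3) there is a Schwartz function $\Psi$ on $U(\mathbb A)$, *independent of $m$*, such that
$$|\mathcal K_m(y,x)|=p^{-mn^2/2}\,\big|\theta^\square(\jmath(y,x)t_m)\big|,\qquad\theta^\square(g)=\sum_{u\in U}\omega^\square(g)\Psi(u).$$

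By reduction theory, every element of $G^\square(\mathbb A)$ has a left $G^\square(\mathbb Q)$-translate of the form $ac$. Here $c$ lies in a fixed compact set, and $a$ is a real diagonal element of the Levi factor whose entries are $\gg1$. At such a point $\mathrm{Ht}\gg1$. Also $|\theta^\square|\ll\mathrm{Ht}^{n/2}$ there, because the sum of a Schwartz function over a lattice stays bounded when the lattice is dilated by such an $a$.

As $V$ is anisotropic, every maximal isotropic subspace of $V\oplus-V$ is the graph of an isometry. Thus $G^\square(\mathbb Q)=P(\mathbb Q)\,\jmath(G(\mathbb Q)\times1)$. The height is left invariant under $P(\mathbb Q)$ and under $\jmath(x,x)$, and it equals $1$ on $\jmath(G(\mathbb R)\times1)$. So there is $g\in x^{-1}G(\mathbb Q)y$ with
$$|\mathcal K_m(y,x)|\ll p^{-mn^2/2}\,\mathrm{Ht}(\jmath(g,1)t_m)^{n/2},\qquad\mathrm{Ht}(\jmath(g,1)t_m)\gg1. \tag{2.6}$$

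Away from $p$ this height is $B(g^p)^{-1}$. To compute it at $p$, let $\varphi$ now run over the normalized characteristic functions of *all* cosets of $p^mM$ in $M$. The mean of the functions $\langle\rho(u)\varphi,\varphi\rangle$ is then $\mathbf 1_M(u_1)\mathbf 1_{p^mM}(u_2)$. Up to a constant of modulus $1$, this is $p^{-mn^2/2}\omega^\square(t_m)$ applied to the spherical vector. Therefore
$$\begin{aligned}p^{-mn^2/2}\,\mathrm{Ht}_p(\jmath(g_p,1)t_m)^{n/2}&=p^{-mn^2}\Big|\sum_\varphi\langle\omega(g_p)\varphi,\varphi\rangle\Big|\\&=|\det g_p|^{n/2}\,\mathrm{vol}\{\xi\in M:\ \xi g_p-\xi\in p^mM\}=\Delta_m(g_p).\end{aligned}$$
This formula also shows that $\Delta_m\le1$ and that $\Delta_m$ is bi-invariant under $H_m$. Both assertions now follow from (2.6). $\square$

## 3. A bound for the sum of the remaining terms

Summed over all $g$, the squares of the majorants in Proposition 2.3 are too large by a logarithm. We remove this loss by averaging over twists.

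Let $T$ be the norm one torus of $E$, and let $T^\circ$ be the maximal compact subgroup of $T(\mathbb A_f^p)$. The group $T(\mathbb Q)\backslash T(\mathbb A_f)/T^\circ$ contains $\mathbb Z_p^\times/\mathcal O^\times$ with finite index. Modulo torsion it is therefore isomorphic to $\mathbb Z_p$. Composing with the determinant gives a homomorphism
$$d:G(\mathbb A_f)\to\mathbb Z_p,$$
trivial on $G(\mathbb Q)$ and on $K^p$. On $H_0$ it equals $c\log_p\det$ for some $c\ne0$, so $d(H_m)=cp^m\mathbb Z_p$ for $m\ge1$. We regard each finite order character $\chi$ of $\mathbb Z_p$ as an automorphic character of $G$ by means of $d$, and call it a *twist*.

For $g\in G(\mathbb A_f^p)$, the ideal generated by $\det g$ is $\mathfrak b/\bar{\mathfrak b}$ for a unique integral ideal $\mathfrak b=\mathfrak b(g)$ prime to $p\bar{\mathfrak b}$. The letter $\mathfrak b$ always denotes such an ideal. We have $N\mathfrak b(g)\le B(g)$. Moreover $d(g)=d(\mathfrak b(g))$, where $d$ also denotes a homomorphism on fractional ideals prime to $p$ which satisfies $d(\alpha\mathcal O)=-c\log_p(\alpha/\bar\alpha)$.

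**Lemma 2.** *(a) The number of $\mathfrak b$ with $N\mathfrak b\le Z$ and with $d(\mathfrak b)$ in a given class modulo $d(H_m)$ is $\ll1+Zp^{-m}$. If $d(\mathfrak b)=0$, then $\mathfrak b=\mathcal O$.*

*(b) For every $\epsilon>0$ one has $\displaystyle\int_{\mathfrak b(g)=\mathfrak b}B(g)^{-n}dg\ll_\epsilon N\mathfrak b^{-1+\epsilon}$. For $\mathfrak b=\mathcal O$ the local factor at $q$ is $1+O(q^{-2})$.*

*(c) The sum of $\Delta_m(g)^2$ over $g\in\mathrm{GL}_n(\mathbb Q_p)/H_m$ is bounded. For $j<m$, the part with $g\notin H_{m-j}$ is $\ll p^{-j/2}$.*

*Proof.* (a) Fix an ideal class, with a representative $\mathfrak c$ prime to $p$. Write $\mathfrak b=\alpha\mathfrak c$. Then $\alpha$ is a primitive vector of the plane lattice $\mathfrak c^{-1}$, since $\mathfrak b$ has no rational prime factor.

The condition on $d(\mathfrak b)$ confines $\alpha/\bar\alpha$ to $p-1$ classes $\zeta$ modulo $\mathfrak p^m$. Each congruence $\alpha\equiv\zeta\bar\alpha\pmod{\mathfrak p^m}$ defines a sublattice of index $p^m$. A plane lattice of covolume $A$ has $O(1+Z/A)$ primitive vectors of squared length at most $Z$. This proves the first claim.

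If $d(\mathfrak b)=0$, let $\alpha$ generate a power of $\mathfrak b$. Then $\alpha/\bar\alpha$ is a root of unity. So $\mathfrak b=\bar{\mathfrak b}$, and $\mathfrak b=\mathcal O$.

(b) By (2.5), the double coset of $z$ contributes $\ll\|z\|^{-1}$ to the local integral. The identity coset contributes $1$ for almost all $q$. For non-split $q$, the sum over $z\ne1$ is $O(q_E^{-1})$, and $q_E=q^2$ if $q$ is inert. For split $q$, the sum over $z\neq1$ with $\sum a_i=e$ is $O(q^{-2})$ if $e=0$, and is $\ll(1+|e|)^nq^{-|e|}$ otherwise. Now multiply over $q$.

(c) Substitute $g=1+p^my$ in the Haar measure $|\det g|^{-n}\prod dg_{ab}$. The sum becomes $\int I(y)^{-2n}dy$ over $M_n(\mathbb Q_p)$, where $M$ has volume $1$.

A class $y$ modulo $M$ is a homomorphism $\mathbb Z_p^n\to(\mathbb Q_p/\mathbb Z_p)^n$, and $I(y)$ is the index of its kernel. There are at most $(e+1)^np^{e(n-1)}$ sublattices of index $p^e$, and each is the kernel of at most $p^{en}$ homomorphisms. So the $y$ with $I(y)=p^e$ contribute at most $(e+1)^np^{-e}$. Finally, $I(y)\le p^j$ implies $g\in H_{m-j}$. $\square$

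Let $\mathcal T^0$ be the span of the functions $\theta_{\Phi,\varphi}$ on $X$, where $\Phi$ is fixed by $K^p$ and $\varphi\in C^\infty(H)$. Let $\mathcal T^{\rm tw}=\sum_\chi\chi\,\mathcal T^0$, the sum being over all twists.

**Proposition 3.1.** *One has $\displaystyle\liminf_{m\to\infty}\frac{\dim(\mathcal T^{\rm tw})^{H_m}}{|X_m|}\ge\beta_W$.*

*Proof.* We may assume $\beta_W>0$. Let $A_m(y,x)$ equal $\mathcal K_m(y,x)$ if $d(y)\equiv d(x)$ modulo $d(H_m)$, and $0$ otherwise. This is the mean of $\chi(y)\mathcal K_m(y,x)\overline{\chi(x)}$ over the twists that are trivial on $H_m$. So the columns of the matrix $A_m$ lie in $(\mathcal T^{\rm tw})^{H_m}$. By Proposition 2.2,
$$\mathrm{tr}\,A_m=(\beta_W+o(1))\,|X_m|. \tag{3.1}$$
We claim that, uniformly in $x$,
$$\sum_{y\in X_m}|A_m(y,x)|^2\le\int_{\mathfrak b(g)=\mathcal O}|f(g)|^2\,dg+o(1). \tag{3.2}$$

Attach to each $y$ an element $g$ as in Proposition 2.3. Distinct $y$ give distinct cosets $gK^pH_m$, and $A_m(y,x)=0$ unless $d(g)\in d(H_m)$. Fix $Y$ and $j$.

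Consider first the cosets with $B(g^p)\le Y$ and $g_p\in H_{m-j}$. Their number is bounded independently of $m$. By Proposition 2.2, only those with $g_p\in H_m$ contribute in the limit. For these $d(\mathfrak b(g^p))\in d(H_m)$, and Lemma 2(a) forces $\mathfrak b(g^p)=\mathcal O$ once $m$ is large. So these cosets contribute at most the right side of (3.2).

To treat the other cosets, let $\Sigma_m(Y)$ be the supremum over $a\in\mathbb Z_p$ of the integral of $B^{-n}$ over the set
$$\{g\in G(\mathbb A_f^p):\ Y<B(g)\le Cp^{mn},\ \ d(g)\equiv a\bmod d(H_m)\}.$$
Sum over $g^p$ with $g_p$ fixed, and then apply Lemma 2(c). The other cosets contribute
$$\ll\Sigma_m(Y)+p^{-j/2}\,\Sigma_m(0). \tag{3.3}$$

Take $\epsilon=1/(2n)$ in Lemma 2(b), and apply Lemma 2(a) on dyadic ranges. The ideals with $Z<N\mathfrak b\le Cp^{mn}$ contribute $\ll Z^{-1/2}+p^{-m/2}$ to $\Sigma_m(Y)$. For each of the finitely many ideals with $N\mathfrak b\le Z$, the integral in Lemma 2(b) converges, so its part with $B>Y$ tends to $0$ as $Y\to\infty$. Hence $\Sigma_m(0)$ is bounded, and
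$$\lim_{Y\to\infty}\ \limsup_{m\to\infty}\ \Sigma_m(Y)=0 .$$
So (3.3) is as small as we please for large $Y$, $j$ and $m$. This proves (3.2).

By Proposition 2.1(b), (2.4) and Lemma 2(b), the integral in (3.2) equals $\beta_W\prod_{q\notin S}(1+O(q^{-2}))$. Every matrix satisfies $|\mathrm{tr}A|^2\le\mathrm{rank}(A)\,\|A\|_{HS}^2$. With (3.1) and (3.2) this gives
$$\liminf_{m\to\infty}\frac{\mathrm{rank}A_m}{|X_m|}\ge\beta_W\prod_{q\notin S}\big(1+O(q^{-2})\big)^{-1}.$$
Neither the space $\mathcal T^{\rm tw}$ nor the implied constant depends on $S$. We conclude by letting $S$ grow. $\square$

## 4. The spectral side

### 4.1. Theta series and central values

Let $\mathcal A_W\subset\mathcal A$ be spanned by the $\pi$ such that $\pi_q$ is a quotient of the Weil representation of $W_q$ for every non-split $q$. For $\phi\in\mathcal A$ and $\mathbf v\in\omega$, the theta lift of $\phi$ is the function $g'\mapsto\langle\theta_{\omega(g')\mathbf v},\phi\rangle$ on $G'(\mathbb Q)\backslash G'(\mathbb A)$. We quote two more results.

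**The root number** ([HKS], [GI, Theorem 11.1], [Pa]; see [LiC] for the global formulation). *The local spaces attached to the $\pi_v$ by dichotomy come from a global space if and only if $\varepsilon(\pi)=+1$. For polynomial weight, the space at infinity is positive definite. Thus*
$$\mathcal A^+=\bigoplus_W\mathcal A_W,$$
*where $W$ runs over the isomorphism classes of positive definite spaces of dimension $n$.*

**The Rallis inner product formula** ([Ic], [GQT, §11], [Ya]). *Let $\phi$ lie in an irreducible $\pi\subset\mathcal A$. The squared norm of its theta lift is a constant multiple of the value at $s=0$ of the meromorphic continuation of*
$$Z(s)=\int_{G(\mathbb A)}F_{\mathbf v,s}(\jmath(g,1))\,\overline{\langle\pi(g)\phi,\phi\rangle}\,dg .$$
*The constant and the section $F_{\mathbf v,s}$ do not depend on $\pi$ or $\phi$. Both $L(s+\frac12,\pi\times\mu)$ and $Z(s)/L(s+\frac12,\pi\times\mu)$ are holomorphic at $s=0$.*

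Let $\mathcal T_W$ be the span of the $\theta_{\mathbf v}$ with $\mathbf v\in\omega_\infty\otimes\omega^p\otimes C^\infty(H)$. Its $K^p$-invariant part of degree $0$ is $\mathcal T^0$.

**Proposition 4.1.** *The space $\mathcal T_W$ is a sum of full isotypic components of $\mathcal A$, and $\mathcal T_W\subset\mathcal A_W\cap\mathcal A^*$.*

*Proof.* Put $\omega'=\omega_\infty\otimes\omega^p\otimes C_c^\infty(\mathrm{GL}_n(\mathbb Q_p))$. This space is stable under $G(\mathbb A)\times G'(\mathbb A)$. Since $G'(\mathbb Q)$ is dense in $G'(\mathbb Q_p)$, it is spanned by the $G'(\mathbb Q)$-translates of $\omega_\infty\otimes\omega^p\otimes C^\infty(H)$. Such translations do not change $\theta_{\mathbf v}$. So $\mathcal T_W$ is the image of $\omega'$. In particular it is a subrepresentation of $\mathcal A$, and it lies in $\mathcal A_W$.

An irreducible $\pi\subset\mathcal A$ is orthogonal to $\mathcal T_W$ exactly when all its theta lifts with $\mathbf v\in\omega'$ vanish. By the inner product formula, this condition depends only on the isomorphism class of $\pi$, and it holds if $L(\frac12,\pi\times\mu)=0$. $\square$

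### 4.2. Counting by root number

**Lemma 3.** *Let $a$ be a compactly supported bi-$K^p$-invariant function on $G(\mathbb A^p_f)$. As $m+k\to\infty$,*
$$\dim\mathcal A(m,k)\asymp\big(p^m(k+1)\big)^{n^2},\qquad\frac{\mathrm{tr}\big(a\,|\,\mathcal A(m,k)\big)}{\dim\mathcal A(m,k)}\to a(1).$$

*Proof.* Let $\mathcal P_k$ be the space of polynomials of degree at most $k$ in the matrix entries of $G(\mathbb R)\subset M_n(\mathbb C)$. By the Peter–Weyl theorem, it is the part of $L^2(G(\mathbb R))$ of polynomial weight and degree at most $k$. So the trace equals
$$\frac1{\mathrm{vol}(K^pH_m)}\int_{G(\mathbb Q)\backslash G(\mathbb A_f)}\ \sum_{\gamma\in G(\mathbb Q)}(a\otimes\mathbf 1_{H_m})(x^{-1}\gamma x)\ \mathrm{tr}(\gamma\,|\,\mathcal P_k)\,dx .$$
Only a finite set of $\gamma$, independent of $m$ and $k$, contributes. For large $m$ only $\gamma=1$ does.

The series $\sum_k\mathrm{tr}(\gamma|\mathcal P_k)t^k$ equals $(1-t)^{-1}\det(1-t\gamma)^{-n}$. For $\gamma\ne1$ its poles lie on the unit circle and have order at most $n^2$. Hence $\mathrm{tr}(\gamma|\mathcal P_k)\ll(k+1)^{n^2-1}$, whereas $\dim\mathcal P_k\asymp(k+1)^{n^2}$. So the term $\gamma=1$ dominates. $\square$

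**Proposition 4.2.** *As $m+k\to\infty$, one has $\dim\mathcal A_W(m,k)/\dim\mathcal A(m,k)\to\beta_W$. More generally, if $b$ lies in the Hecke algebra of $K_\ell$ at a split prime $\ell\neq p$, then*
$$\frac{\mathrm{tr}\big(b\,|\,\mathcal A_W(m,k)\big)}{\dim\mathcal A(m,k)}\to\beta_W\,b(1).$$

*Proof.* Let $S_0$ be the finite set of non-split $q$ with $\beta_q(W_q)\ne1$. By Proposition 2.1(c), the local condition defining $\mathcal A_W$ is automatic outside $S_0$ for representations with a $K^p$-fixed vector.

Fix $q\in S_0$. Let $\mathcal A'(m,k)\supset\mathcal A(m,k)$ be the space obtained by replacing $K_q$ with the group $K'$ of Lemma 1. The two dimensions are comparable. Apply Lemma 3 to the powers of $T_i^*T_i$ on $\mathcal A'(m,k)$. The distribution of its eigenvalues converges to its spectral measure on $L^2(G_q)$, whose support lies strictly below $c_i^2$. So the proportion of eigenvalues exceeding $c_i^2$ tends to $0$.

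The dimension of $\sigma^{K'}$ is bounded over all irreducible $\sigma$ ([Be]). It follows that the $\pi$ which fail to be nearly tempered at some $q\in S_0$ span a subspace of $\mathcal A(m,k)$ of relative dimension $o(1)$.

Let $a_Y$ be the truncation of $\prod_{q\in S_0}\bar f_q$ to the set $B\le Y$. By Lemma 1 and Proposition 2.1(a), on the remaining $\pi$ it converges uniformly, as $Y\to\infty$, to the projection onto $\mathcal A_W$. For fixed $Y$ it is bounded on all $\pi$. Apply Lemma 3 to $a_Y\otimes b$, whose value at $1$ is $\beta_Wb(1)$, and then let $Y\to\infty$. $\square$

## 5. Proof of the theorems, granting the measure

### 5.1. The Iwasawa algebra

Let $\breve{\mathbb Q}_p$ be the completed maximal unramified extension of $\mathbb Q_p$, and let $\mathbb L$ be an algebraic closure of it. Fix an isomorphism of fields $\mathbb C\cong\mathbb L$ under which $E\subset\mathbb C$ induces $\mathfrak p$. Any finite set of complex numbers then lies in a finite extension of $\breve{\mathbb Q}_p$.

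We write $\mathfrak o$ for the ring of integers of such an extension, enlarged as needed, and $\varpi$ for a uniformizer. A *measure* means a bounded distribution with values in some $\mathfrak o[1/p]$. Since $U_{\mathbb C}=U_{\mathfrak p}\otimes\mathbb L$, each $Q\in\omega_\infty$ is a polynomial function of $\xi\in M\subset U^*_{\mathfrak p}$. We prove the following in Section 6.

**Proposition 5.1.** *There is $\Omega\in\mathbb C^\times$ with the following property. For each $\Phi\in\omega^p$ there is a measure $\nu_\Phi$ on $M$ such that*
$$\Theta(Q\otimes\Phi\otimes\varphi)=\Omega^{\deg Q}\int_MQ\,\varphi\ d\nu_\Phi$$
*for all homogeneous $Q\in\omega_\infty$ and all $\varphi\in C^\infty(M)$.*

A measure $\nu$ on $H$ acts on functions by $(\nu\varphi)(y)=\int_H\varphi(\xi y)\,d\nu(\xi)$. Let $\Lambda$ be the ring of these operators. Up to the involution $\xi\mapsto\xi^{-1}$, it is the union of the rings $\mathfrak o[[H]][1/p]$.

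The group $H$ is a uniform pro-$p$ group, with generators $h_1,\dots,h_{n^2}$. By Lazard's theory ([DDMS, Chapter 7]), the graded ring of $\bar{\mathbb F}_p[[H]]$ for the powers of its maximal ideal is a polynomial ring in the symbols $y_i$ of the $h_i-1$. So each $\mathfrak o[[H]]$ is a Noetherian domain, and $\Lambda$ has a skew field of fractions $\mathcal D$.

For $m\ge1$, let $\mathcal V(m,k)$ be the space of functions on $H$ which are polynomials of degree at most $k$ on each coset of $H_m$. It is stable under $\Lambda$. The next lemma is a variant of the estimate of [Ha].

**Lemma 4.** *Let a matrix over $\Lambda$ have rank $r$ over $\mathcal D$. Then the linear map it induces between sums of copies of $\mathcal V(m,k)$ has rank at least*
$$\Big(r-O\big(p^{-m}(k+1)^{-1}\big)\Big)\dim\mathcal V(m,k).$$

*Proof.* Multiplying on both sides by matrices over $\mathcal D$, we can turn the matrix into the identity $1_r$. Clearing denominators, we can turn it into $\nu1_r$, with $0\ne\nu\in\Lambda$, by matrices over $\Lambda$. So it suffices to bound the kernel of $\nu$. Scale $\nu$ to lie in $\mathfrak o[[H]]$ with non-zero reduction $\bar\nu$.

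Let $\mathcal V^\circ$ be the lattice of $\mathfrak o$-valued functions in $\mathcal V(m,k)$. Choose $l\ge0$ minimal with $p^l>k$. Use the coordinates $\xi=\xi_0+p^mt$ on a coset of $H_m$. By Mahler's theorem, an element of $\mathcal V^\circ$ is there an $\mathfrak o$-combination of products of binomial coefficients $\binom{t_{ab}}i$ with $i\le k$. Modulo $p$ these have period $p^l$. So $\mathcal V^\circ/\varpi\mathcal V^\circ$ embeds in the space of functions on $H/H_{m+l}$.

The kernel of $\nu$ is saturated in $\mathcal V^\circ$. Its rank is therefore at most the dimension of the kernel, or equally of the cokernel, of $\bar\nu$ on $\bar{\mathbb F}_p[H/H_{m+l}]$. Put $N=p^{m+l-1}$, so that $h_i^N\in H_{m+l}$. Passing to graded rings, that dimension is at most
$$\dim\ \bar{\mathbb F}_p[y_1,\dots,y_{n^2}]\big/(\mathrm{gr}\,\bar\nu,\ y_1^N,\dots,y_{n^2}^N)\ \ll\ N^{n^2-1}.$$
For the last bound, count the monomials not divisible by the leading monomial of $\mathrm{gr}\,\bar\nu$. Finally, $\dim\mathcal V(m,k)\asymp N^{n^2}$ and $N\asymp p^m(k+1)$. $\square$

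### 5.2. The theta matrix

Let $m\ge1$ and $\phi\in\mathcal A(m,k)$. For $y\in H$ and $1\le i\le h$, the function $g_\infty\mapsto\phi(g_\infty x_iy)$ lies in $\mathcal P_k$. It extends to a polynomial on $M_n(\mathbb C)=M_n(\mathbb L)$, and we may evaluate this polynomial at $g_\infty=y$. The cosets of $H_m$ are Zariski dense, so we obtain an isomorphism
$$\mathcal A(m,k)\ \cong\ \mathcal V(m,k)^h .$$

For $\Phi$ fixed by $K^p$, let $\vec\nu(\Phi)\in\Lambda^h$ be the column whose entries are the restrictions to $H$ of the measures $\nu_{\omega(x_i)\Phi}$. By (2.2) and Proposition 5.1, for $\varphi\in C^\infty(H)$ our isomorphism gives
$$\theta_{Q\otimes\Phi\otimes\varphi}\ \longmapsto\ \Omega^{\deg Q}\ \vec\nu(\Phi)(Q\varphi). \tag{5.1}$$
Let $r_W$ be the dimension of the right $\mathcal D$-span of all the columns $\vec\nu(\Phi)$. Lemma 4, applied to $r_W$ independent columns, gives
$$\frac{\dim\mathcal T_W(m,k)}{\dim\mathcal A(m,k)}\ \ge\ \frac{r_W}h-O\big(p^{-m}(k+1)^{-1}\big). \tag{5.2}$$

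**Lemma 5.** *A measure $\nu$ on $X$ which annihilates $\mathcal T^0$ also annihilates $\mathcal T^{\rm tw}$.*

*Proof.* Call a function of the twist $\chi$ an *Iwasawa function* if it is the integral of $\chi$ against a measure on $\mathbb Z_p$. By Weierstrass preparation, a non-zero Iwasawa function has finitely many zeros.

The space $\mathcal T^0$ is spanned by non-zero vectors $\phi$ lying in irreducible subrepresentations $\pi\subset\mathcal T_W$. Given such a $\phi$, choose $\Phi$ and $\varphi\in C^\infty(H)$ with $\langle\theta_{\Phi,\varphi},\phi\rangle\ne0$. Let $H_j$ fix both $\varphi$ and $\phi$. By (5.1), up to a positive constant,
$$\langle\theta_{\Phi,\chi\varphi},\chi\phi\rangle=\sum_{i=1}^h\ \sum_{y\in H/H_j}\overline{\phi(x_iy)}\ \chi(x_i)^{-1}\int_H\varphi(\xi y)\,\chi(\xi)\,d\nu_{\omega(x_i)\Phi}(\xi),$$
because the two factors $\chi(y)^{\pm1}$ cancel. This is an Iwasawa function, and it is non-zero at $\chi=1$.

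So for all but finitely many $\chi$, the irreducible space $\chi\pi$ is not orthogonal to $\mathcal T_W$. By Proposition 4.1 it is then contained in $\mathcal T_W$, and so $\nu(\chi\phi)=0$. But $\nu(\chi\phi)$ is also an Iwasawa function. It therefore vanishes for every $\chi$. $\square$

**Proposition 5.2.** *One has $r_W\ge\beta_Wh$.*

*Proof.* Choose a matrix $N$ over $\Lambda$, with $h$ columns and of rank $h-r_W$, such that $N\vec\nu(\Phi)=0$ for all $\Phi$. Identify functions on $X$ with $h$-tuples of functions on $H$. By (5.1), $N$ annihilates $\mathcal T^0$.

For each $y\in H$, the components of $\phi\mapsto(N\phi)(y)$ are measures on $X$. By Lemma 5, $N$ therefore annihilates $\mathcal T^{\rm tw}$. Lemma 4, applied to $N$ with $k=0$, gives
$$\dim(\mathcal T^{\rm tw})^{H_m}\le\dim\ker\big(N\,|\,\mathcal V(m,0)^h\big)\le(r_W+o(1))\,[H:H_m].$$
Since $|X_m|=h[H:H_m]$, the assertion follows from Proposition 3.1. $\square$

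### 5.3. Conclusion

*Proof of Theorem B.* Put $\beta=\sum_W\beta_W$, a finite sum. By Proposition 2.1(c), $\mathcal A_W(m,k)=0$ whenever $\beta_W=0$. So $\beta>0$ unless every $\mathcal A^+(m,k)$ is zero. The first limit follows from Proposition 4.2.

By Proposition 4.1, the spaces $\mathcal T_W$ are linearly independent subspaces of $\mathcal A^*$. For $m\ge1$, (5.2) and Proposition 5.2 then give the stated lower bound. Since $\mathcal A^*\subset\mathcal A^+$, the second limit follows for $m\ge1$.

For $m=0$, the quotient $\mathcal A^+(0,k)/\mathcal A^*(0,k)$ embeds in $\mathcal A^+(1,k)/\mathcal A^*(1,k)$. Its dimension is thus $o(k^{n^2})$, while $\dim\mathcal A(0,k)\asymp k^{n^2}$ by Lemma 3. $\square$

*Proof of Theorem A.* Choose an odd split prime $p$ such that $K_p$ is maximal and $\mu$ is unramified above $p$. Apply Theorem B with $m=0$. The hypothesis gives $\beta>0$.

Put $e=n(n-1)/2$. A member $\pi$ of $\mathcal F_K(k)$ contributes $\dim\pi_\infty\cdot\dim\pi_f^K$ to $\dim\mathcal A(0,k)$. Here $\dim\pi_\infty\ll k^e$ by Weyl's formula, and $1\le\dim\pi_f^K\ll1$ by [Be]. Hence
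$$|\mathcal F^+_K(k)|\gg k^{n^2-e}=k^{n(n+1)/2}.$$
There are $O(k^n)$ possible $\pi_\infty$. Each belongs to $O(\dim\pi_\infty)$ members of the family, since $G(\mathbb Q)\backslash G(\mathbb A_f)/K$ is finite. This gives the matching upper bound.

Let $\epsilon>0$. The members with $\dim\pi_\infty\le\epsilon k^e$ number $O(\epsilon k^{n+e})$. Among the other members, those with $\varepsilon(\pi)=+1$ and $L(\frac12,\pi\times\mu)=0$ number at most
$$\frac{\dim\mathcal A^+(0,k)-\dim\mathcal A^*(0,k)}{\epsilon k^e}=o(k^{n+e}).$$
Since $n+e=n(n+1)/2$ and $\epsilon$ is arbitrary, the theorem follows. $\square$

*Proof of Corollary C.* The root number is determined by the local spaces at the non-split places, so $\mathcal F_K^+(k)$ is the same for all the $\mu_i$. By Theorem A, (ii) fails for only $o(k^{n(n+1)/2})$ of its members.

Choose $p\ne\ell$. The unitary Satake parameters at $\ell$ form a compact set, on which the Satake transforms are dense in the continuous functions. By Proposition 4.2, the Satake parameters occurring in $\mathcal A^+(0,k)$ become equidistributed for the Plancherel measure. That measure has support $(S^1)^n/S_n$. So those lying in $J$ account for a subspace of dimension $\gg k^{n^2}$. As above, they come from $\gg k^{n(n+1)/2}$ representations. $\square$

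## 6. The measure

It remains to prove Proposition 5.1. It is a form of the $p$-adic integrality of theta functions with complex multiplication, for which see [MT], [Fi] and [BK]. We give a complete proof, by the method of division functions of Mazur and Tate.

Our bases split $U$ into $n^2$ orthogonal lines. The Heisenberg representation, its models at $\infty$ and $p$, and $\Theta$ all split into the corresponding tensor products. A product of measures is a measure. So it suffices to treat one line $Ee$, provided that the $\Omega$ we find depends only on $E$ and $p$. We absorb $(e,e)$ into $\kappa$.

For $u\in\mathbb Q_p/\mathbb Z_p$ put $\varphi_u(\xi)=\psi_p(u\xi)\mathbf 1_{\mathbb Z_p}(\xi)$. These functions span $C^\infty(\mathbb Z_p)$. Define entire functions
$$F_u(z)=\sum_{i\ge0}\Theta(e^i\otimes\Phi\otimes\varphi_u)\frac{z^i}{i!},\qquad F=F_0 .$$
Measures on $\mathbb Z_p$ correspond to series $\hat F(T)=\int(1+T)^\xi\,d\nu$ in $\mathfrak o[[T]][1/p]$. Define the *germ* of such a series at $u$ to be
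$$\hat F_u(z)=\hat F\big(\psi_p(u)e^{\Omega z}-1\big)=\sum_{i\ge0}\Omega^i\Big(\int\xi^i\varphi_u\,d\nu\Big)\frac{z^i}{i!}.$$
We must find $\hat F$ with $\hat F_u=F_u$ for all $u$.

**Translations.** For $w\in E$ put $\tau_wF(z)=e^{-\kappa\bar w(z+w/2)}F(z+w)$. By (2.1),
$$\rho(w)\rho(z)=e^{\kappa(w\bar z-\bar wz)/2}\rho(w+z)$$
at infinity. Since $\Theta$ is invariant under the adelic operator $\rho(w)$, it follows that $\tau_wF$ is obtained from $F$ by applying $\rho(-w)$ to the finite part $\Phi\otimes\varphi_0$.

Choose an ideal $\mathfrak f$ prime to $p$ such that $\rho(w)\Phi=\Phi$ whenever $w$ is divisible by $\mathfrak f$ away from $p$. Say that $w\in E$ is *adapted* to $u$ if, for some $j\ge0$,
$$w\in\mathfrak f\,\mathfrak p^{-j}\bar{\mathfrak p}^{\,j}\qquad\text{and}\qquad w\equiv u\ \text{ in }E_{\mathfrak p}/\mathcal O_{\mathfrak p}=\mathbb Q_p/\mathbb Z_p .$$
The formulas for $\rho$ at $p$ then give
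$$\tau_wF=F_u. \tag{6.1}$$
In particular $\tau_wF=F$ for $w\in\mathfrak f$.

**The formal group.** Regard $\mathcal E=\mathbb C/\mathfrak f$ as an elliptic curve over $\mathbb L$. It has good ordinary reduction. Let $\mathbb D$ be its kernel of reduction. The torsion of $\mathbb D$ is $\mathcal E[\mathfrak p^\infty]=\mathbb Q_p/\mathbb Z_p$, and the point $u$ is represented by any $w$ adapted to $u$.

Over $\mathfrak o$ the formal group is isomorphic to $\hat{\mathbb G}_m$. We choose the isomorphism so that $u$ corresponds to $1+T=\psi_p(u)$. Define $\Omega$ by
$$\frac{dT}{1+T}=\Omega\,dz .$$
The isogeny $\mathbb C/\mathfrak f\to\mathbb C/\mathcal O$ has degree prime to $p$, so $\Omega$ does not depend on $\mathfrak f$. It plainly does not depend on $\kappa$.

An elliptic function $R$ defines an element of the fraction field of $\mathfrak o[[T]]$, whose germ at $u$ is $R(z+u)$. By Weierstrass preparation, this element lies in $\mathfrak o[[T]][1/p]$ if $R$ has no pole on $\mathbb D$. It lies in $1+T\mathfrak o[[T]]$ if, moreover, $R$ has no zero on $\mathbb D$ and $R(0)=1$.

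**Reduction to the case without zeros.** If $F=0$, then (6.1) shows that there is nothing to prove. Otherwise $F$ has finitely many zeros on $\mathcal E$. The torsion points of order prime to $p$ have distinct reductions. So there is a $p$-integral $w\in E$ such that $F^*=\tau_wF$ has no zero on $\mathbb D$.

The function $F^*$ is attached to another vector of $\omega^p$. After shrinking $\mathfrak f$, the quotient $R=F/F^*$ is elliptic and has no pole on $\mathbb D$. By (6.1), $F_u(z)=R(z+u)F^*_u(z)$. So the assertion for $F^*$ implies it for $F$. We may thus assume that $F$ has no zero on $\mathbb D$ and that $F(0)=1$.

**Construction of $\hat F$.** Let $a\in\mathcal O$ be prime to $\mathfrak p$. It induces an automorphism $[a]$ of the formal group. The function
$$R_a(z)=F(az)/F(z)^{Na}$$
is elliptic and has no zero or pole on $\mathbb D$. So it lies in $1+T\mathfrak o[[T]]$. If $w$ is adapted to $u$, then $aw$ is adapted to $au$. Hence (6.1) gives
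$$F_{au}(az)=R_a(z+u)\,F_u(z)^{Na}. \tag{6.2}$$

Let $\alpha$ generate a positive power of $\bar{\mathfrak p}$, so that $N\alpha$ is a power of $p$. The product
$$\hat F=\prod_{j\ge1}\big(R_\alpha\circ[\alpha]^{-j}\big)^{(N\alpha)^{j-1}}$$
converges $(\varpi,T)$-adically in $1+T\mathfrak o[[T]]$, and it satisfies $\hat F\circ[\alpha]=R_\alpha\hat F^{N\alpha}$.

**Comparison of the germs.** Put $c_u=F_u/\hat F_u\in\mathbb L[[z]]^\times$. By (6.2) we have $c_{\alpha u}(\alpha z)=c_u(z)^{N\alpha}$. Choose $j\ge1$ with $\alpha^ju=u$. Then
$$c_u(\alpha^jz)=c_u(z)^{(N\alpha)^j}.$$
So $c_u(0)$ is a root of unity of order prime to $p$. If $c_u$ had a first non-constant term, of degree $i$, we would get $\alpha^{ij}=(N\alpha)^j$. This is impossible, because $\alpha$ is a unit at $\mathfrak p$. Thus each $c_u$ is a constant root of unity of order prime to $p$, and $c_0=1$.

A series is determined by its germ at $0$. From $c_0=1$ and (6.2) we therefore get $\hat F\circ[a]=R_a\hat F^{Na}$ for *every* $a$ prime to $\mathfrak p$. Comparing germs at $u$ gives $c_{au}=c_u^{Na}$.

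Finally, take a rational integer $a$, prime to $p$, which fixes $u$ and is divisible by the order of $c_u$. Then $c_u=c_u^{a^2}=1$. This proves Proposition 5.1, and with it Theorems A and B and Corollary C. $\square$
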